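\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\im}{\mathrm i}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title{On stabilization of the ground states of the pure power NLS on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the ground states of the nonlinear Schr\"odinger equation (NLS) on the line with nonlinearity $|u|^{p-1}u$ are asymptotically stable, locally in space, under all small $H^1$ perturbations. This holds for every $p\in(2,3+\sqrt3]$ except $p=3$, where it is false, and for every $p\in(3+\sqrt3,5)$ outside a closed countable set. We assume no symmetry, no spectral condition and no Fermi Golden Rule. This extends the results known for $p$ close to $3$.
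\end{abstract}

\section{Introduction}

Our subject is the Cauchy problem, in $(t,x)\in\R\times\R$,
\begin{equation}\label{nls}
\im\dot u+u''+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad u(0)=u_0\in H^1(\R,\C).
\end{equation}
For $1<p<5$ it is globally well posed. The energy, the mass $M(u)=\int|u|^2$ and the momentum $P(u)=\Im\int\bar uu'$ are conserved, see \cite{Caz}. Set
\[
\alpha=\tfrac{p-1}2,\qquad Q=\big((1+\alpha)\sech^2\alpha x\big)^{\frac1{p-1}},\qquad Q_\omega=\omega^{\frac1{p-1}}Q(\sqrt\omega\,x).
\]
The ground states $e^{\im\omega t}Q_\omega$ solve \eqref{nls}. They are orbitally stable \cite{CL,W}: a solution which starts close enough to $Q$ in $H^1$ stays for all times as close as we wish to the set $\{e^{\im\vartheta}Q(\cdot-y)\}$.

It is an old question whether such a solution converges to a ground state, see the survey \cite{Ge}. There are solitons of arbitrarily small $H^1$ norm, so in the energy space the convergence is meant locally in space. For $p=3$ even this fails, because the integrable equation has bound states formed by $Q$ and a small soliton. For the other exponents the linearization has an internal mode, and one has to show that the nonlinearity damps it. Our main result is the following.

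\begin{theorem}\label{main}
There is a countable set $\mathcal E\subset(3+\sqrt3,5)$, closed in $(2,5)$, with the following property. Let $p\in(2,5)$, $p\ne3$, $p\notin\mathcal E$. For every $\epsilon>0$ there is $\delta>0$ such that, if $\|u_0-Q\|_{H^1}<\delta$, then there are $\vartheta,y\in C^1([0,\infty),\R)$ and $\omega_+>0$, $v_+\in\R$, with $|\omega_+-1|+|v_+|\le\epsilon$, for which
\[
\lim_{t\to+\infty}e^{-\im\vartheta(t)}u(t,\cdot+y(t))=e^{\im v_+x}Q_{\omega_+}
\]
weakly in $H^1$ and uniformly on compact sets. Moreover $\dot y\to2v_+$ and $\dot\vartheta\to\omega_++v_+^2$.
\end{theorem}

By the symmetries of \eqref{nls}, the same holds near every ground state and as $t\to-\infty$. Thus in $(2,3+\sqrt3]$, an interval which contains $p=4$, the cubic equation is the only one without asymptotic stability in $H^1$.

The closest results known to us are those of Cuccagna and Maeda. In \cite{CM2} they treat $0<|p-3|\ll1$. In \cite{CM3} they reach some exponents for which the damping occurs at third or fourth order, and in \cite{CM4} exponents $p\le2$ close to $2$. These last two papers take as hypotheses the numerical findings of \cite{CGNT}. Other perturbations of the cubic equation are studied by Martel \cite{Ma1,Ma2} and Rialland \cite{Ri}. For perturbations in weighted spaces, the cubic equation is treated in \cite{CP,LL}, and other nonlinearities, under spectral assumptions, in \cite{BP,BS,CG}. In Theorem \ref{main} the exponent is not close to a special value, and the order at which the internal mode resonates is unbounded as $p\to5$.

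We start from the idea on which Cuccagna, Maeda and Phan \cite{CMP} base their study of the Klein Gordon equation with a potential, and which goes back to \cite{Si,BP,SW}. One chooses coordinates in which the discrete and the continuous modes interact only through resonant terms. These terms act with a definite sign, and they damp the discrete modes if they do not vanish. Their nonvanishing is the Fermi Golden Rule (FGR). It is a hypothesis in \cite{CMP}. Equation \eqref{nls} has no potential that could be perturbed, so here it has to be proved.

We do this in two ways, which we first describe heuristically. Let $\lambda\in(0,1)$ be the frequency of the internal mode. If $\lambda>1/2$, a ground state oscillating with small amplitude $r$ has a tail of the form
\[
c_0e^{-x}+r\,c_1e^{-\sqrt{1-\lambda}\,x}e^{-\im\lambda t},\qquad c_0c_1\ne0.
\]
However small $r$ is, the second term overtakes the first, and so the solution vanishes at isolated points of space--time. Unless $p$ is an odd integer, $f(u)$ is singular at these points and emits waves of arbitrarily high frequency. This happens whether or not the usual FGR coefficient is zero.

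If instead the first resonant harmonic is $N\lambda$ with $N\ge3$, we continue the usual coefficient analytically in $p$ until $N\lambda$ has left the continuous spectrum. There it measures the exponential tail of the $N$th harmonic. As $p\to5$ the oscillation becomes a pure modulation of the phase of $Q$, so all its harmonics are multiples of $Q$ and have nonzero tails.

The proof is organized as follows. In Sect.~\ref{sec:prof} we remove all the nonresonant terms at once, by a Lyapunov--Schmidt reduction in the manner of \cite{CR}. This gives an exact version of the refined profile of \cite{CM1}. In Sect.~\ref{sec:main} we state the main estimates and deduce Theorem \ref{main}. The estimates are proved in Sect.~\ref{sec:est}, using the virial inequality of \cite{KMM}, its combination with a smoothing estimate as in \cite{CM2}, and a functional of the type introduced in \cite{KM}. The two arguments above are the main new ingredient, and are carried out in Sect.~\ref{sec:fgr}. The first is close in spirit, though not in method, to the spreading of the time spectrum used in \cite{KK}.

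We do not decide the exponents in $\mathcal E$, which include those for which $1/\lambda$ is an integer, nor the range $p\le2$. We also obtain no rate of convergence.

\section{Notation and linearization}

\subsection{Notation}
\begin{itemize}
\item From now on $2<p<5$ and $p\neq3$. We denote by $f'$ and $f''$ the real differentials of $f$. The map $f''$ is locally H\"older continuous.
\item We write $\langle u,v\rangle=\Re\int u\bar v$, $\langle x\rangle=\sqrt{1+x^2}$, $\T=\R/2\pi\mathbb Z$ and $\partial_\omega Q=\partial_\omega Q_\omega|_{\omega=1}$.
\item $H^l_c$ is the space of \emph{even} functions $h$ with $\cosh(cx)h\in H^l(\R)$, and $L^2_c=H^0_c$. The values are in $\R$, $\R^2$ or $\C$ according to the context.
\item $\chi:\R\to[0,1]$ is smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We set $\chi_A=\chi(\cdot/A)$.
\end{itemize}

\subsection{The linearization}
Set $\cH\eta=-\eta''+\eta-f'(Q)\eta$. On real and on imaginary functions $\cH$ acts as
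\[
L_+=-\partial^2+1-pQ^{p-1}\quad\text{and}\quad L_-=-\partial^2+1-Q^{p-1},
\]
whose kernels are spanned by $Q'$ and $Q$. For a real pair $Y=(Y^+,Y^-)$, the function $Y^+e^{-\im\mu t}+Y^-e^{\im\mu t}$ solves $\im\dot\eta=\cH\eta$ when $\cL_\mu Y=0$, where
\[
\cL_\mu=\begin{pmatrix}-\partial^2+1-\mu&0\\0&-\partial^2+1+\mu\end{pmatrix}-V,\qquad
V=Q^{p-1}\begin{pmatrix}1+\alpha&\alpha\\ \alpha&1+\alpha\end{pmatrix}.
\]
Much of the next lemma is known, see \cite{CGNT,CoGu,CGP,Kim}. We prove it in Appendix \ref{app}, so that no numerical input is needed.

\begin{lemma}\label{spec}
\begin{itemize}
\item[\textup{(1)}] There is exactly one $\lambda>0$ such that $\cL_\lambda$ has a nontrivial kernel in $L^2(\R)^2$, and $1-\frac{(p-3)^2}4<\lambda^2<1$.
\item[\textup{(2)}] This kernel is spanned by a real even pair $(a,b)=O(e^{-\sqrt{1-\lambda}|x|})$. We have $\int(a^2-b^2)>0$, and $e^{\sqrt{1-\lambda}\,x}a(x)$ has a nonzero limit at $+\infty$.
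\item[\textup{(3)}] The equation $\cL_1Y=0$ has no nonzero bounded solution.
\item[\textup{(4)}] On $(3,5)$ the function $\lambda(p)$ is strictly decreasing, and $\lambda\to0$ as $p\to5$.
\end{itemize}
\end{lemma}

In particular $\lambda>1/2$ for $p\le3+\sqrt3$. Let
\[
\cT=\operatorname{span}_\R\{\im Q,\ \partial_\omega Q,\ Q',\ \im xQ,\ a+b,\ \im(a-b)\}.
\]
We have $L_+\partial_\omega Q=-Q$, $L_-(xQ)=-2Q'$ and $L_\pm(a\pm b)=\lambda(a\mp b)$. Hence $\im\cH$ preserves $\cT$ and has there the eigenvalues $0,\pm\im\lambda$. The form $\langle\im\,\cdot,\cdot\rangle$ is nondegenerate on $\cT$. Indeed, the three consecutive pairs in the list are mutually orthogonal for this form, and $\int Q\partial_\omega Q$, $\int xQQ'$, $\int(a^2-b^2)$ are nonzero.

\subsection{Two linear lemmas}

\begin{lemma}\label{fred}
Let $\mu,c>0$ and consider $\cL_\mu:H^2_c\to L^2_c$.
\begin{itemize}
\item[\textup{(1)}] Let $\mu<1$ and $c<\sqrt{1-\mu}$. For $\mu\ne\lambda$ the operator is invertible. For $\mu=\lambda$ its kernel is spanned by $(a,b)$ and its range is $(a,b)^\perp$. Likewise $L_+:H^2_c\to L^2_c$ is invertible for $c<1$.
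\item[\textup{(2)}] Let $\Re\sqrt{1-\mu}<c<\sqrt{1+\mu}$. Then the operator is injective, and its range is the annihilator of one nonzero even solution $\Psi_\mu$ of $\cL_\mu\Psi_\mu=0$ with $e^{-c|x|}\Psi_\mu\in L^2$.
\item[\textup{(3)}] For $\mu>1$ and $c\le1$, $\Psi_\mu$ is bounded and independent of $c$. We normalize it by $\int\chi|\Psi_\mu|^2=1$. Then, uniformly as $\mu\to\infty$,
\[
\|\Psi_\mu\|_\infty+\mu^{-1/2}\|\Psi_\mu'\|_\infty\lesssim1,\qquad\|Y\|_{H^1_c}\lesssim\|\cL_\mu Y\|_{L^2_c}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Re\kappa\ge0$. The operator $-\partial^2+\kappa^2:H^2_c\to L^2_c$ is invertible if $c<\Re\kappa$. If $c>\Re\kappa$, the only possible preimage of $F$ is
\begin{equation}\label{volt}
h(x)=-\int_x^\infty\frac{\sinh\kappa(s-x)}\kappa F(s)\,ds,\qquad x\ge0.
\end{equation}
Its even extension is in $H^2_c$ exactly when $\int\cosh(\kappa s)F=0$, so the index is $-1$. Since $V:H^2_c\to L^2_c$ is compact, (1) and (2) follow from Lemma \ref{spec} and the symmetry of $\cL_\mu$.

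For (3), put $k=\sqrt{\mu-1}$. We have $V\Psi_\mu\in L^1$ and
\[
\Psi_\mu^+=\Psi_\mu^+(0)\cos kx-\int_0^x\frac{\sin k(x-s)}k(V\Psi_\mu)^+ds,\qquad
\Psi_\mu^-=(-\partial^2+1+\mu)^{-1}(V\Psi_\mu)^-.
\]
So $\Psi_\mu$ is bounded, and for large $\mu$ it differs from $(\Psi_\mu^+(0)\cos kx,0)$ by $O(\mu^{-1/2}\|\Psi_\mu\|_\infty)$. This gives the first bound. By \eqref{volt} and the formula for $(-\partial^2+1+\mu)^{-1}$,
\[
\sqrt\mu\,\|Y\|_{L^2_c}+\|Y'\|_{L^2_c}\lesssim\|\cL_\mu Y+VY\|_{L^2_c},
\]
and for large $\mu$ the term $VY$ is absorbed on the left.
\end{proof}

Until the end of Sect.~\ref{sec:est} we assume that $1/\lambda$ is not an integer. We define $N\ge2$, $c$, $c_0$ and a local norm by
\begin{equation}\label{defN}
(N-1)\lambda<1<N\lambda,\quad c=\tfrac{1-(N-1)\lambda}2,\quad c_0=\tfrac c4,\quad\|\eta\|_\loc=\|e^{-c_0|x|}\eta\|_{L^2}.
\end{equation}
For $e\in\cT$ let $\ell_e(Y)=\int(Y^+\bar e-Y^-e)$, so that $\ell_e(\eta,\bar\eta)=-2\im\langle\im\eta,e\rangle$.

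\begin{lemma}\label{smooth}
For all $\mu\in\R$ and all compactly supported $Y\in H^1(\R,\C^2)$ with $\cL_\mu Y\in L^1$,
\[
\|Y\|_\loc\le C\|\cL_\mu Y\|_{L^1}+C\sum_e|\ell_e(Y)|.
\]
Here $e$ runs over a basis of $\cT$, and $C$ depends neither on $\mu$ nor on the support.
\end{lemma}

\begin{proof}
Otherwise there are $\mu_n$ and $Y_n$ with $\|Y_n\|_\loc=1$ for which $\|\cL_{\mu_n}Y_n\|_{L^1}$ and $\ell_e(Y_n)$ tend to $0$. Each component $h$ of $Y_n$ solves $-h''+\kappa^2h=F$ with $\kappa^2=1\mp\mu_n$ and
\[
\|F\|_{L^1(|x|\ge X)}\le Ce^{-c_0X}+o(1)\qquad\text{for all }X\ge0.
\]
For any root with $\Re\kappa\ge0$, the compact support of $h$ gives
\begin{equation}\label{rad}
|h'+\kappa h|(x)\le\|F\|_{L^1(x,\infty)},\qquad|h'-\kappa h|(x)\le\|F\|_{L^1(-\infty,x)}.
\end{equation}
Hence $\|h'\|_\infty+|\kappa|\|h\|_\infty\lesssim1$. It follows that $\mu_n$ is bounded and that $|Y_n|\lesssim\langle x\rangle$. A subsequence converges, locally uniformly, to a pair $(\mu,Y)$ with $\cL_\mu Y=0$, $\|Y\|_\loc=1$ and $\ell_e(Y)=0$.

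By \eqref{rad}, for each component of $Y$ the function $h'\pm\kappa h$ decays exponentially at $\pm\infty$. If $\kappa\ne0$, then $h$ decays exponentially; when $\kappa$ is imaginary we use both roots. If $\kappa=0$, then $h$ is bounded. By Lemma \ref{spec}, and by the exchange of components when $\mu<0$, we get $\mu\in\{0,\pm\lambda\}$, and $Y$ lies in the complex span of the $(e,\bar e)$, $e\in\cT$. Since the form is nondegenerate on $\cT$, this gives $Y=0$, a contradiction.
\end{proof}

\section{The refined profile}\label{sec:prof}

We work with functions $h(\theta,x)=\sum_jh_j(x)e^{-\im j\theta}$ on $\T\times\R$ whose coefficients $h_j$ are real and even. This class is preserved by $f$. Within it we consider the spaces
\[
X^s=H^s(\T,H^1_c),\qquad Y^s=H^s(\T,L^2_c).
\]
The operator $\cL=-\im\lambda\partial_\theta+\cH$ acts as $L_+$ on $h_0$, and as $\cL_{j\lambda}$ on $(h_j,h_{-j})$. It annihilates $\xi=ae^{-\im\theta}+be^{\im\theta}$. It also annihilates the space $\cR^s$ of \emph{radiation fields}
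\[
g=\sum_{j\ge N}\gamma_j\big(\Psi^+_{j\lambda}e^{-\im j\theta}+\Psi^-_{j\lambda}e^{\im j\theta}\big),\qquad\gamma_j\in\R,\qquad\|g\|_{\cR^s}^2=\sum j^{2s}\gamma_j^2.
\]

\begin{proposition}[Refined profile]\label{prof}
For small $r\ge0$ there are $\Omega=\Omega(r)$, $w=w_r\in X^2$ and $g=g_r\in\cR^2$ such that
\begin{gather}
\im\lambda\partial_\theta w+w''-\Omega w+f(w)=\chi g,\label{eqw}\\
|\Omega-1|\lesssim r,\qquad\|w-Q_\Omega-r\xi\|_{X^2}+\|g\|_{\cR^2}\lesssim r^2.\label{estw}
\end{gather}
For $z=re^{-\im\theta}$ set $\phi[z]=w_r(\theta,\cdot)$ and $g[z]=g_r(\theta,\cdot)$. Near $z=0$ these maps are $C^1$ with values in $H^1_c$ and $L^\infty$ respectively, $\phi[z]$ is bounded in $H^2_c$, and
\[
\phi[0]=Q,\qquad D\phi[0]z=za+\bar zb,\qquad\|Dg[z]\|_\infty+\|\partial_xg[z]\|_\infty\lesssim|z|.
\]
\end{proposition}

\begin{proof}
Let $\cL^\Omega=-\im\lambda\partial_\theta-\partial^2+\Omega-f'(Q_\Omega)$ and $\mathcal B=\partial_\Omega\cL^\Omega|_{\Omega=1}$. The function $\xi_\Omega=\xi(\theta,\sqrt\Omega x)$ satisfies $\cL^\Omega\xi_\Omega=(\Omega-1)\im\lambda\partial_\theta\xi_\Omega$. We differentiate at $\Omega=1$ and pair with $\xi$ on $\T\times\R$, obtaining
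\[
\langle\mathcal B\xi,\xi\rangle=2\pi\lambda\int(a^2-b^2)\ne0.
\]
Now apply Lemma \ref{fred} to each harmonic. For $F\in Y^s$ the equation
\begin{equation}\label{lin}
\cL\psi+\beta\,\mathcal B\xi+\chi\tilde g=F,\qquad\psi\perp\xi,
\end{equation}
has a unique solution $(\psi,\beta,\tilde g)\in X^s\times\R\times\cR^s$, of norm $\lesssim\|F\|_{Y^s}$. The coefficients of $\tilde g$ are
\begin{equation}\label{coef}
\gamma_j=\int(F_j,F_{-j})\cdot\Psi_{j\lambda}\,dx.
\end{equation}

Put $w=Q_\Omega+r(\xi+\psi)$, $\Omega=1+\beta$, $g=r\tilde g$, and
\[
n_\Omega(h)=f(Q_\Omega+h)-f(Q_\Omega)-f'(Q_\Omega)h.
\]
Then \eqref{eqw} is \eqref{lin} with
\begin{equation}\label{fix}
F=r^{-1}n_\Omega(r(\xi+\psi))-(\cL^\Omega-\cL)\psi-(\cL^\Omega-\cL-\beta\mathcal B)\xi.
\end{equation}
Consider the ball $\|\psi\|_{X^2}+|\beta|+\|\tilde g\|_{\cR^2}\le C_1r$. Since $X^1\subset L^\infty$ and $f\in C^2$, we have $\|n_\Omega(h)\|_{Y^2}\lesssim\|h\|_{X^2}^2$ for small $h$. So the map defined by \eqref{lin} and \eqref{fix} preserves the ball, if $C_1$ is large and then $r$ is small.

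By the H\"older continuity of $f''$, for $r>0$ the function $F$ is $C^1$ in $(r,\psi,\beta)$, from $\R\times X^1\times\R$ to $Y^1$. On the ball, $\partial_rF=O(1)$, and the Lipschitz constant of $F$ in $(\psi,\beta)$ tends to $0$ with $r$, both for $s=0$ and for $s=1$. The ball is complete for these two norms. We obtain a fixed point, which satisfies \eqref{estw}. By the implicit function theorem it is $C^1$ in $r>0$ for $s=1$, with bounded derivative.

Next differentiate \eqref{lin} in $r$ and pair with $\xi$. This gives
\[
\Omega'(r)\langle\mathcal B\xi,\xi\rangle=\tfrac12\langle f''(Q)(\xi,\xi),\xi\rangle+o(1)=o(1),
\]
because $f''(Q)(\xi,\xi)$ has only even harmonics. So $Q_{\Omega(|z|)}$ is $C^1$ in $z$, with zero differential at $0$. The derivatives $\partial_r$ and $r^{-1}\partial_\theta$ of $r\psi$ and $r\tilde g$ are $O(r)$ in $X^1$ and $\cR^1$. By interpolation they are continuous in $r$ for the norms with $s=3/4$, which control the supremum in $\theta$. This proves the $C^1$ statements. The $H^2_c$ bound comes from \eqref{eqw}, and the bound on $\partial_xg$ from Lemma \ref{fred}(3).
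\end{proof}

The whole resonant interaction is contained in the number
\[
\gamma(r)=\|g_r\|_{\cR^0}=\Big(\frac1{2\pi}\int_\T\int_\R\chi|g_r|^2\,dx\,d\theta\Big)^{1/2}.
\]
The following takes the place of hypothesis (H4) of \cite{CMP}. It is proved in Sect.~\ref{sec:fgr}.

\begin{proposition}[Fermi Golden Rule]\label{fgr}
There is a countable set $\mathcal E\subset(3+\sqrt3,5)$, closed in $(2,5)$, such that for $p\notin\mathcal E\cup\{3\}$ the number $1/\lambda$ is not an integer and $\gamma(r)>0$ for all small $r>0$.
\end{proposition}

\section{Coordinates and main estimates}\label{sec:main}

Let $T_{\omega,v}h=e^{\im vx}\omega^{1/(p-1)}h(\sqrt\omega x)$ and $\Phi=T_{\omega,v}\phi[z]$. The tangent space at $Q$ to the family $e^{\im\vartheta}\Phi(\cdot-y)$ is $\cT$. Fix a small $\epsilon>0$. By orbital stability and the implicit function theorem, if $\delta$ is small we can write for all $t\ge0$
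\begin{gather}
u(t,x)=e^{\im\vartheta}(\Phi+\eta)(t,x-y),\qquad\langle\im\eta,e\rangle=0\quad\text{for all }e\in\cT,\label{coord}\\
|\omega-1|+|v|+|z|+\|\eta\|_{H^1}\le\epsilon.\nonumber
\end{gather}
The parameters are $C^1$ in $t$, because $u\in C^1(\R,H^{-1})$.

By \eqref{eqw},
\[
\im\omega\lambda\partial_\theta\Phi+\Phi''-2\im v\Phi'-(\omega\Omega+v^2)\Phi+f(\Phi)=R,\qquad R:=\omega T_{\omega,v}(\chi g[z]).
\]
Therefore
\begin{equation}\label{eta1}
\im\dot\eta+\eta''-\dot\vartheta\eta-\im\dot y\eta'+f(\eta)+\mathcal F=0,
\end{equation}
where
\begin{align*}
\mathcal F&=f(\Phi+\eta)-f(\Phi)-f(\eta)+R+\cM,\\
\cM&=\im\dot\omega\partial_\omega\Phi+\im\dot v\partial_v\Phi+\im D_z\Phi(\dot z+\im\omega\lambda z)-(\dot\vartheta-\omega\Omega-v^2)\Phi-\im(\dot y-2v)\Phi'.
\end{align*}
We also use \eqref{eta1} in the form
\begin{equation}\label{eta2}
\begin{aligned}
\im\dot\eta&=\cH\eta-R-\cM+\cN,\\
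\cN&=(\dot\vartheta-1)\eta+\im\dot y\eta'-f(\Phi+\eta)+f(\Phi)+f'(Q)\eta.
\end{aligned}
\end{equation}
Set $\cG=\cG(z)=\|\sqrt\chi\,g[z]\|_{L^2}$ and
\[
\cD=|\dot\omega|+|\dot v|+|\dot z+\im\omega\lambda z|+|\dot\vartheta-\omega\Omega-v^2|+|\dot y-2v|.
\]
By Proposition \ref{prof} there is $e(t)\in\cT$, of norm comparable to $\cD$, such that
\begin{equation}\label{Mexp}
\|e^{3c_0|x|}(\cM-\im e(t))\|_{L^2}=o(1)\,\cD\qquad\text{as }\epsilon\to0.
\end{equation}
Pair \eqref{eta2} with the elements of $\cT$. The terms $\im\dot\eta$ and $\cH\eta$ drop out, and we get $\cD\lesssim\cG+(\epsilon+\cD)\|\eta\|_\loc$. Also $|f(\Phi+\eta)-f(\Phi)-f(\eta)|\lesssim|\Phi||\eta|$, since $p>2$. Hence
\begin{equation}\label{basic}
\cD\lesssim\cG+\epsilon\|\eta\|_\loc,\qquad|\cN|\lesssim\epsilon(|\eta|+|\eta'|),\qquad\|e^{2c_0|x|}\mathcal F\|_{L^2}\lesssim\cG+\|\eta\|_\loc.
\end{equation}

\begin{proposition}[Main estimates]\label{est}
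If $\epsilon$ is small enough, then
\[
\int_0^\infty\Big(\|\eta\|_\loc^2+\gamma(|z|)^2+\Big|\frac d{dt}M(\eta)\Big|+\Big|\frac d{dt}P(\eta)\Big|\Big)dt<\infty.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
We assume Propositions \ref{fgr} and \ref{est}. The functions $\|\eta\|_\loc^2$ and $\gamma(|z|)^2$ are Lipschitz in $t$, so they tend to $0$. Since $\eta$ is bounded in $H^1$, it tends to $0$ weakly in $H^1$ and locally uniformly. Since $\gamma$ is continuous, and positive on $(0,\epsilon]$, we have $z\to0$.

The function $\phi[z]$ is even, so $P(\Phi)=vM(\Phi)$ and
\begin{equation}\label{MP}
M(u)-M(\eta)=M(\Phi)+O(\|\eta\|_\loc),\quad P(u)-P(\eta)=vM(\Phi)+O(\|\eta\|_\loc).
\end{equation}
The left hand sides converge as $t\to\infty$. Since $M(\Phi)=\omega^{\frac{5-p}{2(p-1)}}M(\phi[z])$, first $\omega$ and then $v$ converge. Finally $\cD\to0$ by \eqref{basic}, which gives the limits of $\dot y$ and $\dot\vartheta$.
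\end{proof}

\section{Proof of Proposition \ref{est}}\label{sec:est}

We take $A$ large, and then $\epsilon\le A^{-3}$ small in terms of $A$. The implicit constants do not depend on $A$, on $\epsilon$, or on the time $T>2$.

Fix a smooth even function $d_0\ge0$ equal to $|x|$ for $|x|\ge1$. Set
\begin{gather*}
\zeta=e^{-d_0/A},\qquad\varphi=\int_0^x\zeta^2,\qquad\tilde v=\frac{P(u)-P(\eta)}{M(u)-M(\eta)},\\
\tilde\eta=e^{-\im\tilde vx}\eta,\qquad W=\zeta\tilde\eta,\qquad\Sigma^2=\|W'\|_{L^2}^2+\|\eta\|_\loc^2.
\end{gather*}
By \eqref{MP}, $|\tilde v-v|\lesssim\|\eta\|_\loc$. We have $|W|\lesssim\langle x\rangle^{1/2}\Sigma$, and so
\begin{equation}\label{sig}
\begin{gathered}
\|\eta'\|_{L^2(|x|\le2A)}+A^{-1}\|\eta\|_{L^2(|x|\le2A)}+\|\eta'\|_\loc\lesssim\Sigma,\\
\|(1-\chi_A)\eta\|_\loc\lesssim A^{-1/2}\Sigma.
\end{gathered}
\end{equation}
The identities below are justified by mollification in $x$, since $\eta$ is continuous in $H^1$ and $\im\dot\eta+\eta''$ is continuous in $L^2$. From \eqref{eta1},
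\[
\tfrac d{dt}M(\eta)=2\langle\im\mathcal F,\eta\rangle,\qquad\tfrac d{dt}P(\eta)=-2\langle\mathcal F,\eta'\rangle.
\]
Hence
\begin{equation}\label{quad}
\big|\tfrac d{dt}M(\eta)\big|+\big|\tfrac d{dt}P(\eta)\big|+|\dot{\tilde v}|\lesssim\Sigma^2+\cG^2.
\end{equation}
This quadratic bound is the reason for using $\tilde v$ instead of $v$.

\subsection{Estimate of the continuous variable $\eta$}

\begin{lemma}\label{cont}
We have $\int_0^T\Sigma^2\lesssim1+\int_0^T\cG^2$.
\end{lemma}

\begin{proof}
Let $I=\Im\int\varphi\bar{\tilde\eta}\tilde\eta'=O(A\epsilon^2)$. By \eqref{eta1},
\begin{align*}
\dot I={}&2\|W'\|_{L^2}^2+\int(\log\zeta)''|W|^2-\frac{p-1}{p+1}\int|\eta|^{p-1}|W|^2\\
&+(\dot y-2\tilde v)\langle\im W',W\rangle-\dot{\tilde v}\int\varphi|\eta|^2-\langle e^{-\im\tilde vx}\mathcal F,2\varphi\tilde\eta'+\varphi'\tilde\eta\rangle.
\end{align*}
The second term is $O(\|\eta\|_\loc^2)$. For the third we follow \cite{KMM}. It is comparable to $K=\int e^{(p-1)|x|/A}|W|^{p+1}$. We integrate by parts on each half line, where the boundary term at $0$ has a good sign, and find
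\[
K\lesssim A\int e^{(p-1)|x|/A}|W|^p|W'|\lesssim A\|\eta\|_\infty^{\frac{p-1}2}K^{1/2}\|W'\|_{L^2}.
\]
So $K\lesssim A^2\epsilon\Sigma^2$. By \eqref{basic} and \eqref{quad}, the fourth and fifth terms are $O(\epsilon)(\Sigma^2+\cG^2)$. Since $|\varphi|\le|x|$, the last term is $O(\Sigma(\cG+\|\eta\|_\loc))$. Integrating in time we obtain
\begin{equation}\label{vir}
\int_0^T\Sigma^2\lesssim1+\int_0^T\big(\|\eta\|_\loc^2+\cG^2\big).
\end{equation}

Now let $\tau(t)$ be a cutoff supported in $[0,T]$ and equal to $1$ on $[1,T-1]$, with $|\dot\tau|\le2$. By \eqref{eta2}, $h=\tau\chi_A\eta$ solves $\im\dot h=\cH h+F_1+F_2$, where
\[
F_1=-\tau\chi_A(R+\cM),\qquad F_2=\tau(2\chi_A'\eta'+\chi_A''\eta+\chi_A\cN)+\im\dot\tau\chi_A\eta.
\]
The term $F_2$ is supported in $|x|\le2A$. By \eqref{coord}, \eqref{basic} and \eqref{sig},
\[
\|e^{c_0|x|}F_1\|_{L^2}+A^{1/2}\|F_2\|_{L^2}+\sum_e|\ell_e(h,\bar h)|\lesssim\cG+A^{-1/2}\Sigma+|\dot\tau|.
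\]
We apply Lemma \ref{smooth} to the Fourier transform in $t$ of $(h,\bar h)$. We bound the $L^1_x$ norms by the two $L^2_x$ norms just displayed, and then use Plancherel's theorem in $t$. With \eqref{sig}, this gives
\[
\int_0^T\|\eta\|_\loc^2\lesssim1+\int_0^T\big(\cG^2+A^{-1}\Sigma^2\big).
\]
Inserting this in \eqref{vir} proves the lemma.
\end{proof}

\subsection{Estimate of the discrete variable $z$}

The field $g[z]$ has infinitely many harmonics. Its size far from the origin is therefore controlled by $\cG$ only on average in time. Put
\[
\cG_A(z)^2=A^{-1}\int e^{-|x|/A}|g[z]|^2dx.
\]

\begin{lemma}\label{aver}
We have $\int_0^T\big(\cG_A^2+\gamma(|z|)^2\big)\lesssim1+\int_0^T\cG^2$.
\end{lemma}

\begin{proof}
On the circle $|z|=r$ the mean of $\cG^2$ is $\gamma(r)^2$. By Parseval's identity and Lemma \ref{fred}(3), the mean of $\cG_A^2$ is $O(\gamma(r)^2)$. Both $\cG$ and $\cG_A$ are Lipschitz in $z$, uniformly in $A$. For $0\le s\le L:=4\pi/\lambda$,
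\[
|z(t+s)-e^{-\im\omega(t)\lambda s}z(t)|\lesssim\int_t^{t+L}\cD.
\]
It follows that
\[
\gamma(|z(t)|)^2\lesssim\int_t^{t+L}(\cG^2+\cD^2),\qquad\int_t^{t+1}\cG_A^2\lesssim\gamma(|z(t)|)^2+\int_t^{t+L}\cD^2.
\]
We integrate in $t$, noting that all the integrands are bounded, and use \eqref{basic} and Lemma \ref{cont}.
\end{proof}

Let $G(x)=g[z](\sqrt\omega x)$ and $J=\langle\im\eta,\chi_AG\rangle=O(1)$. From $\cL g=0$ we get
\[
\im\omega\lambda\partial_\theta G=\cH G+O(\epsilon|G|).
\]
By Proposition \ref{prof}, $\dot G=\omega\lambda\partial_\theta G+O(\epsilon A\cD)$ for $|x|\le2A$. So \eqref{eta2} gives
\[
\dot J=-\langle R+\cM,\chi_AG\rangle+\langle2\chi_A'\eta'+\chi_A''\eta,G\rangle
+O\Big(\epsilon\int\chi_A\big((|\eta|+|\eta'|)|G|+A\cD|\eta|\big)\Big).
\]
We have $\|G\|_{L^2(|x|\le2A)}\lesssim A^{1/2}\cG_A$. By \eqref{sig}, the last two terms are then $O(A^{-1/2}\Sigma(\cG_A+\cD))$. The resonant term has a sign:
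\[
\langle R,\chi_AG\rangle=\omega^{\frac p{p-1}}\int\cos(vx)\,(\chi|g[z]|^2)(\sqrt\omega x)\,dx\ge\tfrac12\cG^2.
\]

To treat $\cM$, observe that $\lambda\partial_\theta\langle\im g,e\rangle=\langle\im g,\im\cH e\rangle$ for $e\in\cT$. The eigenvalues of $\im\cH$ on $\cT$ are $0,\pm\im\lambda$, while $g$ contains only harmonics with $|j|\ge2$. Hence $\langle\im g[z],e\rangle=0$ for all $e\in\cT$. By \eqref{Mexp} and a change of variable,
\[
|\langle\cM,\chi_AG\rangle|\lesssim\big(o(1)+e^{-c_0A}\big)\cD\,\|g[z]\|_\loc\lesssim A^{-1/2}\cD\,\cG_A,
\]
provided $\epsilon$ is small in terms of $A$. Altogether,
\[
\tfrac12\cG^2\le-\dot J+CA^{-1/2}(\Sigma^2+\cG^2+\cG_A^2).
\]
Lemmas \ref{cont} and \ref{aver} now give $\int_0^T\cG^2\lesssim1+A^{-1/2}\int_0^T\cG^2$. For large $A$ we conclude that $\int_0^\infty\cG^2<\infty$. The same two lemmas and \eqref{quad} complete the proof of Proposition \ref{est}.\qed

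\section{Proof of Proposition \ref{fgr}}\label{sec:fgr}

\subsection{The case $\lambda>1/2$}\label{sec:zeros}

Here $N=2$. Suppose that $g_r=0$ for some small $r>0$. Then $w=w_r$ solves
\begin{equation}\label{breather}
\im\lambda\partial_\theta w+w''-\Omega w+f(w)=0.
\end{equation}
Set $\kappa=\sqrt{\Omega-\lambda}$, $E(x)=e^{-\kappa|x|}$, and $k_j=\sqrt{j\lambda-\Omega}$ for $j\ge2$. Since $w$ decays exponentially, testing \eqref{breather} against free waves gives
\begin{equation}\label{norad}
\int_{\T\times\R}f(w)\,e^{\im j\theta-\im k_jx}\,d\theta\,dx=0\qquad\text{for all }j\ge2.
\end{equation}
We will show that this is impossible.

\begin{lemma}\label{zeros}
If $r$ is small enough, the zero set $Z\subset\T\times\R$ of $w$ is finite and nonempty. The function $w$ is locally $C^{1,1/2}$, and its differential $\R^2\to\C$ is invertible on $Z$. With $d=\min(1,\operatorname{dist}(\cdot,Z))$, and with constants depending on $r$,
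\[
|w|\simeq E\,d,\qquad\|w(\cdot,x)\|_{H^2(\T)}\lesssim E.
\]
\end{lemma}

\begin{proof}
Until the last paragraph the constants are independent of $r$. Let $h=w-Q_\Omega$ and $F=f(w)-f(Q_\Omega)$, so that $-h_j''+(\Omega-j\lambda)h_j=F_j$. For $j\le1$ we solve this with the decaying Green function, and for $j\ge2$ with \eqref{volt}. In both cases
\begin{equation}\label{green}
\langle j\rangle^{1/2}|h_j(x)|+|h_j'(x)|\lesssim\int_\R e^{-\kappa(x-s)_+}|F_j(s)|\,ds,\qquad x\ge0.
\end{equation}
Write $\|\cdot\|$ for the norm of $H^2(\T)$. By \eqref{estw}, $\|h(x)\|\lesssim re^{-c|x|}$. Also
\[
\|F(x)\|\lesssim(Q_\Omega+\|h(x)\|)^{p-1}\|h(x)\|\lesssim e^{-c|x|}\|h(x)\|.
\]
By \eqref{green} and Minkowski's inequality, a bound $\|h(x)\|\lesssim re^{-\beta|x|}$ improves to the same bound with $\min(\beta+c/2,\kappa)$ in place of $\beta$. After finitely many steps, $\|F(x)\|\lesssim re^{-(\kappa+c)|x|}$.

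The Green functions with $j\le0$ decay at least at the rate $\sqrt\Omega>\kappa$. Therefore there is a fixed $c'>0$ such that, for $x\ge0$,
\begin{equation}\label{tail}
h=c_1e^{-\kappa x}e^{-\im\theta}+O(re^{-(\kappa+c')x}),\qquad c_1=\frac1{2\kappa}\int e^{\kappa s}F_1(s)\,ds.
\end{equation}
The remainder and its $x$ derivative satisfy this bound in $H^2(\T)$. As $r\to0$, $F_1/r$ tends to $(V(a,b))^+$. By dominated convergence, $c_1/r$ tends to $\lim_{x\to\infty}e^{\sqrt{1-\lambda}\,x}a(x)$, which is nonzero.

At a zero of $w$ with $x\ge0$ we have $Q_\Omega=|h|\lesssim r$, so $x$ is large when $r$ is small. There $h=-Q_\Omega$, and \eqref{tail} gives, as $r\to0$,
\[
\partial_xw=\big(\kappa-\sqrt\Omega+o(1)\big)Q_\Omega,\qquad\partial_\theta w=(\im+o(1))Q_\Omega.
\]
So the differential is invertible. The zeros with $x<0$ are covered by evenness.

Now fix $r$. For large $|x|$ we have $w=c_1Ee^{-\im\theta}(1+o(1))$. Thus $Z$ is compact, hence finite. The loop $\theta\mapsto w(\theta,x)$ has winding number $0$ at $x=0$ and $-1$ for large $x$, so $Z\neq\emptyset$. Both $w$ and $w'$ are bounded in $H^2(\T)$, and $w''$ is bounded by \eqref{breather}. This gives $w\in C^{1,1/2}$. The two estimates follow.
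\end{proof}

From now on the constants may depend on $r$. Let $\Pi_K$ be the Fourier multiplier $\chi(j/K)$ in $\theta$, and set
\[
m(K)=\sup_xE(x)^{-1}\|(1-\Pi_K)w(\cdot,x)\|_{L^2(\T)}.
\]
By Lemma \ref{zeros},
\[
m(K)\lesssim K^{-2},\qquad|w-\Pi_Kw|\lesssim K^{-3/2}E,\qquad|\partial_\theta^l\Pi_Kw|\lesssim_lK^{l-1}E\quad(l\ge1).
\]
For large $K$ let $\rho_K=\sum_{q\in Z}\chi(K|\cdot-q|)$, and split $f(w)=F^1+F^2+F^3$ with
\[
F^1=\rho_Kf(w),\quad F^2=(1-\rho_K)f(\Pi_Kw),\quad F^3=(1-\rho_K)\big(f(w)-f(\Pi_Kw)\big).
\]
On the support of $1-\rho_K$ we have $d\ge1/K$, and so $|\Pi_Kw|\simeq Ed$. There the $l$th differential of $f$ at $\Pi_Kw$ is $O((Ed)^{p-l})$. Using the chain rule for $F^2$, we find for every $n$
\begin{equation}\label{split}
\|F^1\|_{L^1(\T\times\R)}\lesssim K^{-p-2},\quad|\partial_\theta^nF^2|\lesssim_nK^nE^p,\quad\|F^3(\cdot,x)\|_{L^2(\T)}\lesssim m(K)E^p.
\end{equation}
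We use this splitting for the harmonics $J\le|j|\le2J$, where $J$ is large and
\[
K=J^\varsigma,\qquad\varsigma=\tfrac{29}{30}.
\]
For these harmonics $F^2_j=O(J^{-n}E^p)$ for every $n$.

\medskip\noindent\emph{Step 1: the term $F^3$ is negligible.}
For $j\ne0$, \eqref{green} holds with $w$ and $f(w)$ in place of $h$ and $F$. By \eqref{split} and Minkowski's inequality,
\[
E^{-1}\Big(\sum_{J\le|j|\le2J}|w_j|^2\Big)^{1/2}\lesssim K^{-p-2}+J^{-1/2}m(K).
\]
Sum over dyadic $J$. We see that a bound $m(K)\lesssim K^{-s}$ implies the same bound with $\min(\varsigma(p+2),\varsigma s+\frac12)$ in place of $s$. For $s\le7$ we have $\varsigma s+\frac12\ge s+\frac14$, so in finitely many steps we reach $s=\varsigma(p+2)$. Since $\varsigma^2(p+2)>p+\frac32$,
\begin{equation}\label{mK}
m(K)=o(J^{-p-3/2}).
\end{equation}
Let $I_j$ be the integral in \eqref{norad} with $F^1$ in place of $f(w)$. By \eqref{norad}, \eqref{split} and \eqref{mK},
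\begin{equation}\label{small}
\frac1J\sum_{J\le j\le2J}|j^{p+2}I_j|^2\to0\qquad\text{as }J\to\infty.
\end{equation}

\noindent\emph{Step 2: the radiation emitted by the zeros.}
For $q=(\theta_q,x_q)\in Z$ let $H_q=f\circ dw(q)$. This function on $\R^2$ is homogeneous of degree $p$ and smooth away from $0$. Since $w\in C^{1,1/2}$, replacing $f(w)$ by $H_q(\cdot-q)$ near each $q$ changes $F^1$ by $O(K^{-p-5/2})=o(J^{-p-2})$ in $L^1$.

The Fourier transform of $(1-\chi(|\cdot|))H_q$ decreases rapidly at infinity. By scaling, and since $J/K$ is a positive power of $J$,
\[
I_j=\sum_{q\in Z}e^{\im j\theta_q-\im k_jx_q}\widehat H_q(-j,k_j)+o(J^{-p-2}).
\]
On $\C=\R^2$ we have $f(u)=\frac2{p+1}\partial_{\bar u}|u|^{p+1}$. Away from the origin, the Fourier transform of $|u|^{p+1}$ is
\[
\pi2^{p+3}\,\frac{\Gamma(\frac{p+3}2)}{\Gamma(-\frac{p+1}2)}\,|\cdot|^{-p-3}.
\]
The constant is nonzero because $p$ is not an odd integer. As $dw(q)$ is invertible, $\widehat H_q$ is homogeneous of degree $-p-2$, smooth and nowhere zero on $\R^2\setminus\{0\}$. Since $k_j/j\to0$,
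\[
j^{p+2}\widehat H_q(-j,k_j)\to C_q:=\widehat H_q(-1,0)\ne0.
\]

It remains to see that different zeros do not cancel. If $(\theta,x)\ne(0,0)$ in $\T\times\R$, then
\[
\sum_{J\le j\le2J}e^{\im j\theta-\im k_jx}=O(J^{1/2}).
\]
For $\theta\ne0$ this follows by summation by parts. For $\theta=0$ we compare the sum with the integral, and take $k_j$ as the variable of integration. Therefore the left hand side of \eqref{small} tends to $\sum_{q\in Z}|C_q|^2>0$. This contradiction shows that, when $\lambda>1/2$, we have $\gamma(r)>0$ for all small $r>0$.

\subsection{The case $\lambda\le1/2$}

Now $p>3$. Fix $N\ge3$ and let
\[
\mathcal I_N=\{p\in(3,5):(N-1)\lambda(p)<1\}.
\]
By Lemma \ref{spec}(4) this is an interval with right endpoint $5$. In this subsection $N\lambda$ may lie on either side of $1$.

Consider formal power series in $z$,
\[
\mathbf a=Q+\sum_{m\ge1}z^ma_m,\qquad\mathbf b=Q+\sum_{m\ge1}z^mb_m,\qquad(a_1,b_1)=(a,b),
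\]
and the system
\begin{equation}\label{hier}
\lambda z\partial_z\mathbf a+\mathbf a''-\mathbf a+(\mathbf{ab})^\alpha\mathbf a=0,\qquad
-\lambda z\partial_z\mathbf b+\mathbf b''-\mathbf b+(\mathbf{ab})^\alpha\mathbf b=0.
\end{equation}
These are \eqref{nls} and its conjugate, with $e^{\im t}\mathbf a$ and $e^{-\im t}\mathbf b$ in place of $u$ and $\bar u$, and with $\partial_t=-\im\lambda z\partial_z$ on the series. At order $m$ they read
\[
\cL_{m\lambda}(a_m,b_m)=G_m.
\]
Here $G_m/Q^p$ is a polynomial in the $a_l/Q$ and $b_l/Q$ with $l<m$, and in each monomial the indices add up to $m$.

As long as $m\lambda<1$ we have $0<1-m\lambda<\sqrt{1-m\lambda}$. So Lemma \ref{fred}(1) gives, by induction,
\[
(a_m,b_m)\in H^2_{1-m\lambda},\qquad G_{m+1}=O(e^{-(p-(m+1)\lambda)|x|}).
\]
On $\mathcal I_N$ we have $(N+1)\lambda<2<p-1$, so $G_N\in L^2_1$. Using Lemma \ref{fred}(2) with weight $1$, we define on all of $\mathcal I_N$
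\[
\Gamma_N(p)=\int G_N\cdot\Psi_{N\lambda}\,dx.
\]
Whether $\Gamma_N(p)$ vanishes does not depend on how $(a,b)$ and $\Psi_{N\lambda}$ are normalized.

\begin{lemma}\label{lead}
If $p\in\mathcal I_N$ and $N\lambda>1$, then $\gamma(r)=|\Gamma_N|r^N+O(r^{N+1})$.
\end{lemma}

\begin{proof}
We solve \eqref{eqw} to order $r^N$, with
\[
w=Q_\Omega+\sum_{m=1}^Nr^mh^{(m)},\qquad\Omega=1+\sum_{m=1}^{N-1}r^m\Omega_m,\qquad g=r^Ng^{(N)},
\]
and $h^{(1)}=\xi$. We can expand in $r$ at fixed $x$, because $Q>0$. At order $m\ge2$ we get \eqref{lin} for $h^{(m)}$ and $\Omega_{m-1}$. The right hand side is a trigonometric polynomial of degree at most $m$. By induction, and since $\partial_\Omega^lQ_\Omega|_{\Omega=1}=O(Qe^{l\lambda|x|})$, it consists of multiples of earlier $h^{(l)}$ and of terms $O(e^{-(p-m\lambda)|x|})$.

For $m<N$ no radiation field is needed, and the coefficients of $h^{(m)}$ are in $H^2_{1-m\lambda}$. For $m=N$ they are in $H^2_c$. The harmonics $\pm m$ at order $m$ do not involve the $\Omega_l$, and they obey the recursion \eqref{hier}. So by \eqref{coef} the only coefficient of $g^{(N)}$ is $\gamma_N=\Gamma_N$.

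We claim that the error left in \eqref{eqw} is $O(r^{N+1})$ in $Y^0$. Up to such an error we may replace $Q_\Omega$ by its Taylor polynomial in $r$. Then $w=Q+\sum_{m\le N}r^mw^{(m)}$, with $|w^{(m)}|\lesssim Qe^{m\lambda|x|}$ and also $|w^{(N)}|\lesssim e^{-c|x|}$. Only the term $f(w)$ needs an argument. Put $\tau=re^{\lambda|x|}$ and fix a small $\tau_0>0$.

Where $\tau\le\tau_0$, $w/Q$ is close to $1$, and the Taylor remainder of $f(w)$ is
\[
O(Q^p\tau^{N+1})=O(r^{N+1}e^{-|x|}).
\]
Where $\tau\ge\tau_0$, the Taylor polynomial itself satisfies this bound. Moreover $|w|\lesssim Q\tau^{N-1}+r^Ne^{-c|x|}\lesssim r^{N-1}e^{-c|x|}$ there, so $|f(w)|\lesssim r^{N+1}e^{-pc|x|}$. This proves the claim.

The approximate solution lies in the ball used in the proof of Proposition \ref{prof}, if $C_1$ is large. The contraction estimate for $s=0$ then gives $\|g_r-r^Ng^{(N)}\|_{\cR^0}\lesssim r^{N+1}$.
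\end{proof}

\begin{lemma}\label{near5}
We have $\Gamma_N(p)\ne0$ for all $p$ sufficiently close to $5$.
\end{lemma}

\begin{proof}
Take $p$ so close to $5$ that $\lambda<1/(2N)$. Then $(a_N,b_N)$ is defined as well, and we work modulo $z^{N+1}$. All the bounds are uniform as $p\to5$.

We pass to the variable $Z=\lambda z$, and a dot now stands for $Z\partial_Z$. Define series $\varrho(Z,x)$, $\sigma(Z)$ and $S(Z,x)$ by
\[
\mathbf a=\varrho\,e^{\sigma/\lambda+\lambda S},\qquad\mathbf b=\varrho\,e^{-\sigma/\lambda-\lambda S},\qquad S(Z,0)=0,
\]
with constant terms $Q$, $0$, $0$. The index $m$ denotes the coefficient of $Z^m$ in these series and in their products. System \eqref{hier} becomes
\begin{equation}\label{hydro}
\varrho''-\varrho+\varrho^p+\dot\sigma\varrho+\lambda^2(\dot S+S'^2)\varrho=0,\qquad(\varrho^2)\dot{}+2(\varrho^2S')'=0.
\end{equation}
For \eqref{nls}, with energy $\mathsf E=\int\frac12|u'|^2-\frac1{p+1}|u|^{p+1}$, one has
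\[
\frac{d\mathsf E}{dt}=0,\qquad\frac{d^2}{dt^2}\int x^2|u|^2=16\,\mathsf E+\frac{4(5-p)}{p+1}\int|u|^{p+1}.
\]
These identities use only the equation, its conjugate and integration by parts. So they hold order by order for \eqref{hier}, whose coefficients decay exponentially. For $1\le m\le N$ they give
\begin{equation}\label{var}
m^2\int x^2(\varrho^2)_m+\nu\int(\varrho^{p+1})_m=0,\qquad\nu=\frac{4(5-p)}{(p+1)\lambda^2}.
\end{equation}

Let $\|h\|_m=\sup e^{-m|x|/(2N)}|h|$. We claim that $(a,b)$ can be normalized by $\sigma_1=1$, and that then
\begin{equation}\label{claim}
|\sigma_m|+\|\varrho_m/Q\|_m+\|S_m\|_m+\|S_m'\|_m\lesssim1,\qquad1\le m\le N.
\end{equation}
These quantities are finite because $\lambda<1/(2N)$. Assume \eqref{claim} for the indices below $m$. Let $\mathsf b=0$ if $m=1$, and $\mathsf b=1$ otherwise. The second equation in \eqref{hydro} gives $(\varrho^2S')_m=\frac m2\int_x^\infty(\varrho^2)_m$, and so
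\[
\|S_m\|_m+\|S_m'\|_m\lesssim\|\varrho_m/Q\|_m+\mathsf b.
\]
The first equation gives
\[
L_+\varrho_m=m\sigma_mQ+\lambda^2mS_mQ+O(\mathsf b\,Qe^{m|x|/(2N)}).
\]
As in Lemma \ref{fred}(1), $L_+^{-1}$ is bounded on even functions for the norm $\|\cdot/Q\|_m$, uniformly for $p\in[4,5]$. Hence
\begin{equation}\label{rhom}
\|(\varrho_m+m\sigma_m\partial_\omega Q)/Q\|_m\lesssim\lambda^2|\sigma_m|+\mathsf b.
\end{equation}
At $\omega=1$ let $K_1=\partial_\omega\int x^2Q_\omega^2$ and $K_2=\partial_\omega\int Q_\omega^{p+1}$. By scaling, they have nonzero limits as $p\to5$. Inserting \eqref{rhom} in \eqref{var} we obtain
\[
\sigma_m\big(m^2K_1+\nu K_2+O(\lambda^2(1+\nu))\big)=O(\mathsf b(1+\nu)).
\]
For $m=1$ we have $\sigma_1\ne0$, since otherwise $\varrho_1=S_1=0$ and $(a,b)=0$. So we can normalize $\sigma_1=1$, and the bracket vanishes. This shows that $\nu$ is bounded and that $K_1+\nu K_2\to0$. For $m\ge2$ the bracket is then $(m^2-1)K_1+o(1)$, so $\sigma_m$ is bounded. This proves \eqref{claim}.

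We return to $z=Z/\lambda$. By \eqref{claim}, $\sigma/\lambda=z+O(\lambda)$ coefficientwise, and the nonconstant coefficients of $\varrho/Q$ and $\lambda S$ are $O(\lambda)$ in the norms $\|\cdot\|_m$. Hence the coefficient of $z^N$ in $(\mathbf{ab})^\alpha\mathbf a=\varrho^pe^{\sigma/\lambda+\lambda S}$ is
\[
F=Q^p\Big(\frac1{N!}+O(\lambda e^{|x|/2})\Big).
\]
By \eqref{hier}, $-a_N''+(1-N\lambda)a_N=F$.

If $\Gamma_N(p)=0$, then $\cL_{N\lambda}Y=G_N$ has a solution in $H^2_1$, by Lemma \ref{fred}(2). By uniqueness in $L^2$ this solution is $(a_N,b_N)$. Integrating by parts, we get
\[
\int\cosh(\sqrt{1-N\lambda}\,x)F\,dx=0.
\]
But this integral equals $\frac1{N!}\int Q^p\cosh x\,dx+o(1)$, which is positive near $p=5$.
\end{proof}

\begin{lemma}\label{isol}
The zeros of $\Gamma_N$ have no accumulation point in $\mathcal I_N$.
\end{lemma}

\begin{proof}
Fix $p_0\in\mathcal I_N$ and freeze the weights $1-m\lambda(p_0)$, $m<N$. By the formula for $Q$, the functions $(Qe^{|x|})^{\pm1}$ and $Q^{p-1}e^{2|x|}$ are analytic in $p$ near $p_0$, with values in $L^\infty$. Since $\int(a^2-b^2)\ne0$, the implicit function theorem shows that $\lambda$, and a suitably normalized $(a,b)$, are analytic.

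By Lemma \ref{fred}(1) and induction, $(a_m,b_m)\in H^2_{1-m\lambda(p_0)}$ for $m<N$, and then $G_N\in L^2_1$, are analytic. The operators $\cL_{N\lambda}:H^2_1\to L^2_1$ form an analytic family, injective and of index $-1$, also where $N\lambda=1$. Adding a fixed vector that spans a complement of the range at $p_0$ makes the family invertible. So $\Psi_{N\lambda}$ can be chosen analytic near $p_0$.

Thus $\Gamma_N$ is locally analytic, up to a nonzero factor. The interval $\mathcal I_N$ is connected, and the statement follows from Lemma \ref{near5}.
\end{proof}

To conclude, let $\mathcal E$ consist of the $p\in(3,5)$ for which $1/\lambda$ is an integer, together with those for which $(N-1)\lambda<1<N\lambda$ and $\Gamma_N(p)=0$ for some $N\ge3$. On $\mathcal E$ we have $\lambda\le1/2$, so $\mathcal E\subset(3+\sqrt3,5)$.

The function $\lambda$ is continuous and strictly decreasing, so the exponents of the first kind form a sequence tending to $5$. By Lemma \ref{isol}, those of the second kind can accumulate in $(2,5)$ only at exponents of the first kind. Hence $\mathcal E$ is countable and closed in $(2,5)$. Sect.~\ref{sec:zeros} and Lemma \ref{lead} now give Proposition \ref{fgr}.\qed

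\appendix
\section{Proof of Lemma \ref{spec}}\label{app}

Put $s=\sech^2\alpha x$, $S=\partial+\tanh\alpha x$, and
\[
L_2=-\partial^2+1+(\alpha-1)s,\qquad L_3=-\partial^2+1-(\alpha-1)(2\alpha-1)s.
\]
We use the following identities from \cite{CGNT}, see also \cite{Ma1}. They can be checked by expanding the products:
\[
L_-=S^*S,\qquad L_2=SS^*,\qquad SL_+S^*=S^*L_3S.
\]
Let $\mu>0$ and $\cL_\mu Y=0$. Then $q=Y^+-Y^-$ solves $L_+L_-q=\mu^2q$, and so $S^*L_3S^2q=\mu^2Sq$. Therefore $U_3=S^2q$ and $U_2=\mu^{-1}L_3U_3$ satisfy
\begin{equation}\label{dual}
L_2U_2=\mu U_3,\qquad L_3U_3=\mu U_2.
\end{equation}
We recover $Y$ from $U$ through
\[
Sq=\mu^{-1}S^*U_2,\qquad Y^++Y^-=\mu^{-1}S^*Sq,\qquad q=\mu^{-1}L_+(Y^++Y^-).
\]
So $Y\mapsto U$ is a bijection between two solution spaces of dimension four. In both directions it preserves parity, boundedness, square integrability and exponential bounds.

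Let $k=|p-3|/2$, so that $0<k<\min(1,\alpha)$. One of $L_2$, $L_3$ has a positive potential, and is $>1$ as a form. The other has the potential $-k(k+\alpha)s$, with ground state $\sech^{k/\alpha}\alpha x$ and lowest eigenvalue $1-k^2>0$. Consider, for real $U$ and $0<\mu\le1$,
\[
\mathcal Q_\mu(U)=\int|U'|^2+(\alpha-1)s\big(U_2^2-(2\alpha-1)U_3^2\big)+\big(U_2^2+U_3^2-2\mu U_2U_3\big).
\]
The form $\mathcal Q_1$ is defined whenever $U'$ and $U_2-U_3$ are in $L^2$.

The function $\tanh\alpha x$ solves $-h''=2\alpha^2sh$ and has a fixed sign on each half line. Hence $\int h'^2\ge2\alpha^2\int sh^2$ whenever $h(0)=0$. Since $k(k+\alpha)<2\alpha^2$, every $\mathcal Q_\mu$ is positive definite on the hyperplane where the component with negative potential vanishes at $0$. Consequently
\begin{equation}\label{one}
\text{no form $\mathcal Q_\mu$ is nonpositive on a space of dimension two.}
\end{equation}

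We have $\mathcal Q_1(1,1)=-2(\alpha-1)^2\int s<0$, and this stays negative after a wide cutoff. On the other hand $\mathcal Q_\mu\ge0$ for $\mu^2\le1-k^2$. So the largest $\lambda$ for which $\mathcal Q_\lambda\ge0$ on $H^1\times H^1$ lies in $(0,1)$. The operator of $\mathcal Q_\lambda$ has spectrum starting at $0$ and essential spectrum $[1-\lambda,\infty)$. So \eqref{dual} has a nonzero $L^2$ solution $U^\lambda$ for $\mu=\lambda$. It is unique up to a factor by \eqref{one}. It is even, because odd pairs lie in the hyperplane. The identity
\[
\langle L_2U^\lambda_2,U^\lambda_2\rangle\langle L_3U^\lambda_3,U^\lambda_3\rangle=\lambda^2\langle U^\lambda_2,U^\lambda_3\rangle^2
\]
gives $\lambda^2>1-k^2$.

Let $U\ne0$ solve \eqref{dual}. If $\mu<1$ and $U\in L^2$, then $\int U_2U_3>0$ and $\mathcal Q_1(U)=-2(1-\mu)\int U_2U_3<0$. If $\mu=1$ and $U$ is bounded, then $U'$ and $U_2-U_3$ decay exponentially and $\mathcal Q_1(U)=0$. In either case, if $\mu\ne\lambda$, integration by parts shows that $U$ is $\mathcal Q_1$-orthogonal to $U^\lambda$. This contradicts \eqref{one}. We have proved (3), and (1) for $\mu\le1$.

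For $\mu\ne1$, Levinson's theorem \cite[Ch.~3, Theorem 8.1]{CoL} gives, for both systems, a basis of solutions asymptotic at $+\infty$ to the exponential solutions of the system without potential. We claim that no nonzero $L^2$ solution is $O(e^{-\sqrt{1+\mu}\,x})$ at $+\infty$. Arguments of the following kind are used in \cite{CGP}.

For such a solution, up to a factor, $U=e^{-\sqrt{1+\mu}\,x}((1,-1)+o(1))$. Let $(x_0,\infty)$, with $x_0\ge-\infty$, be the largest interval on which $U_2>0>U_3$. Some component $U_l$ belongs to $H^1_0(x_0,\infty)$. Then
\[
0<\int_{x_0}^\infty U_lL_lU_l=\mu\int_{x_0}^\infty U_2U_3<0,
\]
which proves the claim. For $\mu>1$ every $L^2$ solution would decay at this rate, so (1) is complete. For $\mu=\lambda$ the claim gives the nonzero limit in (2). Furthermore $\lambda\int(a^2-b^2)=\langle L_-q,q\rangle>0$ for $q=a-b$, since $Sq\ne0$.

Finally let $p>3$, so that $\alpha=1+k$. In the variable $X=\alpha x$,
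\[
\frac\alpha k\mathcal Q_\mu=\int\frac{(1+k)^2}k|\partial_XU|^2+\frac{U_2^2+U_3^2-2\mu U_2U_3}k+\big(U_2^2-(2k+1)U_3^2\big)\sech^2X\,dX.
\]
For fixed $\mu<1$ and $U\ne0$ this is strictly decreasing in $k\in(0,1)$. Hence so is $\lambda$. Testing $\mathcal Q_\lambda\ge0$ on pairs of multiples of $\sech^{k/\alpha}\alpha x$ gives $\lambda^2\lesssim1-k^2$, which tends to $0$ as $p\to5$. This proves (4).\qed

\begin{thebibliography}{99}

\bibitem{BP} V.~Buslaev, G.~Perelman, \emph{On the stability of solitary waves for nonlinear Schr\"odinger equations}, Amer. Math. Soc. Transl. Ser. 2, 164 (1995).

\bibitem{BS} V.~Buslaev, C.~Sulem, \emph{On asymptotic stability of solitary waves for nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003).

\bibitem{Caz} T.~Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10 (2003).

\bibitem{CL} T.~Cazenave, P.-L.~Lions, \emph{Orbital stability of standing waves for some nonlinear Schr\"odinger equations}, Comm. Math. Phys. 85 (1982).

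\bibitem{CGNT} S.-M.~Chang, S.~Gustafson, K.~Nakanishi, T.-P.~Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. 39 (2007).

\bibitem{CoL} E.~Coddington, N.~Levinson, \emph{Theory of ordinary differential equations}, McGraw--Hill (1955).

\bibitem{CoGu} M.~Coles, S.~Gustafson, \emph{A degenerate edge bifurcation in the 1D linearized nonlinear Schr\"odinger equation}, Discrete Contin. Dyn. Syst. 36 (2016).

\bibitem{CG} C.~Collot, P.~Germain, \emph{Asymptotic stability of solitary waves for one dimensional nonlinear Schr\"odinger equations}, preprint (2023).

\bibitem{CGP} C.~Collot, P.~Germain, E.~Pacherie, \emph{Absence of embedded spectrum for nonlinear Schr\"odinger equations linearized around one dimensional ground states}, preprint (2025).

\bibitem{CR} M.~Crandall, P.~Rabinowitz, \emph{Bifurcation from simple eigenvalues}, J. Funct. Anal. 8 (1971).

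\bibitem{CM1} S.~Cuccagna, M.~Maeda, \emph{Coordinates at small energy and refined profiles for the nonlinear Schr\"odinger equation}, Ann. PDE 7 (2021).

\bibitem{CM2} S.~Cuccagna, M.~Maeda, \emph{The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$}, J. Funct. Anal. 288 (2025).

\bibitem{CM3} S.~Cuccagna, M.~Maeda, \emph{On the asymptotic stability of ground states of the pure power NLS on the line at 3rd and 4th order Fermi Golden Rule}, preprint (2024).

\bibitem{CM4} S.~Cuccagna, M.~Maeda, \emph{On the asymptotic stability on the line of ground states of the pure power NLS with $0\le2-p\ll1$}, preprint (2024).

\bibitem{CMP} S.~Cuccagna, M.~Maeda, T.~V.~Phan, \emph{On small energy stabilization in the NLKG with a trapping potential}, Nonlinear Anal. 146 (2016).

\bibitem{CP} S.~Cuccagna, D.~Pelinovsky, \emph{The asymptotic stability of solitons in the cubic NLS equation on the line}, Appl. Anal. 93 (2014).

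\bibitem{Ge} P.~Germain, \emph{A review on asymptotic stability of solitary waves in nonlinear dispersive problems in dimension one}, preprint (2024).

\bibitem{Kim} T.~Kim, \emph{Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations}, arXiv:2610.26111.

\bibitem{KK} A.~Komech, A.~Komech, \emph{Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field}, Arch. Ration. Mech. Anal. 185 (2007).

\bibitem{KM} M.~Kowalczyk, Y.~Martel, \emph{Kink dynamics under odd perturbations for (1+1)-scalar field models with one internal mode}, Math. Res. Lett. 31 (2024).

\bibitem{KMM} M.~Kowalczyk, Y.~Martel, C.~Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, J. Eur. Math. Soc. 24 (2022).

\bibitem{LL} Y.~Li, J.~L\"uhrmann, \emph{Asymptotic stability of solitary waves for the 1D focusing cubic Schr\"odinger equation under even perturbations}, preprint (2024).

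\bibitem{Ma1} Y.~Martel, \emph{Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode}, Probab. Math. Phys. 3 (2022).

\bibitem{Ma2} Y.~Martel, \emph{Asymptotic stability of small standing solitary waves of the one-dimensional cubic-quintic Schr\"odinger equation}, Invent. Math. 237 (2024).

\bibitem{Ri} G.~Rialland, \emph{Asymptotic stability of solitons for near-cubic NLS equation with an internal mode}, preprint (2024).

\bibitem{Si} I.~M.~Sigal, \emph{Nonlinear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993).

\bibitem{SW} A.~Soffer, M.~I.~Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999).

\bibitem{W} M.~I.~Weinstein, \emph{Lyapunov stability of ground states of nonlinear dispersive evolution equations}, Comm. Pure Appl. Math. 39 (1986).

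\end{thebibliography}
\end{document}
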